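\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\tH}{\widetilde{\mathcal{H}}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Tame Representations and Kazhdan Quotients of Braid Groups]{Tame Representations of the Infinite Braid Group and Kazhdan Quotients of Braid Groups}
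\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Semi-cosimplicial Hilbert spaces are used to study tame unitary representations of the infinite braid group and, through them, the finite braid groups. For every non-pure braid $\beta$ and all large $n$, the quotient of $\BB_n$ by the single relation $\beta=1$ has a commutator subgroup with Kazhdan's property (T). If the exponent sum of $\beta$ is not zero, the quotient itself has (T), with a spectral gap independent of $n$. In particular, Coxeter's groups $\BB_n/\ncl{\sigma_1^k}$, $k\ge3$, have property (T) for large $n$ exactly when $k$ is odd. We also prove a braided version of Lieberman's theorem.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{EGK26} Evans, Gohm and K\"ostler, continuing \cite{GK09}, attach a semi-cosimplicial Hilbert space (SCH) to each unitary representation of the infinite braid group. Recall that $\BB_n$ is presented by generators $\sigma_1,\ldots,\sigma_{n-1}$ and relations
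\[
\sigma_j\sigma_{j+1}\sigma_j=\sigma_{j+1}\sigma_j\sigma_{j+1},\qquad
\sigma_i\sigma_j=\sigma_j\sigma_i\quad\text{if } |i-j|\ge2,
\]
and that $\BB_\infty=\bigcup_n\BB_n$. A braid is pure if it induces the trivial permutation. The exponent sum is the homomorphism $\deg:\BB_n\to\ZZ$ with $\deg\sigma_j=1$. A unitary representation of $\BB_\infty$ is tame if the vectors fixed by all but finitely many generators are dense. For the symmetric group $\Sym_\infty$ the tame representations were classified by Lieberman \cite{Li72}, see also \cite{Ol85}. Section 7 of \cite{EGK26} derives this classification from the theory of SCHs and asks what that theory can do for $\BB_\infty$.

We take up this question, and find that its strongest consequences concern the finite braid groups. A finitely generated group has Kazhdan's property (T) if every unitary representation with almost invariant vectors has a non-zero invariant vector \cite{BHV08}. Braid groups do not have (T), since they map onto $\ZZ$. Our main result (Theorem \ref{T:main}) says that one relation changes this completely. If $\beta$ is any non-pure braid, then for all large $n$ the commutator subgroup of $\BB_n/\ncl{\beta}$ has property (T). If moreover $\deg\beta\ne0$, there is a constant $C$, independent of $n$, such that
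\begin{equation}\label{E:gap}
\|v\|^2\le C\sum_{j=1}^{n-1}\|\sigma_jv-v\|^2
\end{equation}
for every unitary representation of $\BB_n/\ncl{\beta}$ and every vector $v$ orthogonal to the invariant vectors. Both conditions on $\beta$ are necessary for \eqref{E:gap}.

The basic examples are the groups $\BB_n/\ncl{\sigma_1^k}$. Coxeter \cite{Co59} showed that they are finite exactly when $\frac1n+\frac1k>\frac12$. For $k=2$ they are the symmetric groups, and infinite Coxeter groups never have (T) \cite{BJS88}. Several of them act on complex hyperbolic spaces without fixed points \cite{DM86}. To our knowledge no infinite member of this family was known to have (T). We find that for odd $k$ all members with large $n$ have it. For instance, adding the relation $\sigma_1^3=1$ to Artin's presentation gives an infinite Kazhdan group once $n$ is large.

The closest earlier work concerns $\mathrm{Aut}(F_n)$. Kaluba, Kielak and Nowak \cite{KKN21} exploit the positivity of products of Laplacians of commuting generators. Nitsche \cite{Ni26} obtains (T) for large $n$ from a limit of harmonic cocycles, and Fournier-Facio, Sauer and Schesler \cite{FSS26} give an algebraic criterion which also covers Brin--Thompson groups. We use both the positivity and the passage to a limit. In those families a finite symmetric group permutes the indices of the generators. Here the generators form a chain and there is no such symmetry. We replace it by exponential weights along the chain, which force the limit to be tame. The use of a slowly varying cut-off is in the spirit of Knabe's criterion for spin chains \cite{Kn88}. The paper is arranged as follows.

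In Section 2 we recall the tower of a tame representation and prove a criterion for tameness.

In Section 3 we prove a Lieberman theorem for $\BB_\infty$. Tame representations of bounded rank, or of subexponential growth, are sums of representations induced from framed braid groups. The later sections do not depend on this.

In Section 4 we introduce non-splitting representations. For these a strand which passes over or under its neighbours at random loses its innovation exponentially fast, and we deduce a vanishing theorem for cohomology.

In Section 5 we transfer this theorem to the groups $\BB_n$.

In Section 6 we prove the main result and apply it to Coxeter's groups.

\section{Tame Representations and Innovation Spaces}

Representations are unitary, and we write $gv$ for the action of $g$ on $v$. For $m\ge0$ let $K_m=\langle\sigma_j:j>m\rangle\subset\BB_\infty$.

\begin{definition}
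For a representation of $\BB_\infty$ on $\CH$, let $\CH_m$ be the space of $K_m$-fixed vectors and $P_m$ the orthogonal projection onto it. The spaces $\CD_m=\CH_m\ominus\CH_{m-1}$, $m\ge1$, are the innovation spaces. The closure of $\bigcup_m\CH_m$ is the tame part of $\CH$, and $\CH$ is tame if it equals its tame part.
\end{definition}

This is the tower of the canonical SCH of \cite{EGK26}, with all indices raised by one. Since $\BB_m$ commutes with $K_m$, it preserves $\CH_m$. Hence the tame part is a subrepresentation, and subrepresentations of tame representations are tame.

We need the braids which move one block of strands past another. For $m\le p$ and $N\ge0$ put
\[
\omega(m,p,N)=d_0d_1\cdots d_N,\qquad d_i=\sigma_{p+i-1}\cdots\sigma_{m+i+1}\sigma_{m+i}.
\]
This braid $\omega$ carries the strands $m,\ldots,m+N$ to the positions $p,\ldots,p+N$. The braid relations give
\begin{equation}\label{E:block}
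\omega\sigma_i\omega^{-1}=
\begin{cases}
\sigma_{i+p-m}&\text{if } m\le i<m+N,\\
\sigma_{i-N-1}&\text{if } m+N<i<p+N.
\end{cases}
\end{equation}
In particular, for $N=0$,
\begin{equation}\label{E:run}
(\sigma_{p-1}\cdots\sigma_m)\,\sigma_{i+1}=\sigma_i\,(\sigma_{p-1}\cdots\sigma_m)\qquad(m\le i\le p-2).
\end{equation}

The next lemma is the toy de Finetti theorem of \cite[Section 2]{EGK26}, applied to a representation and to its mirror image. We include a direct proof.

\begin{lemma}\label{L:toy}
$\sigma_m\CD_m\subset\CD_{m+1}$ and $\sigma_m^{-1}\CD_m\subset\CD_{m+1}$ for all $m\ge1$.
\end{lemma}

\begin{proof}
Let $z\in\CD_m$ and $z_p=\sigma_{p-1}\cdots\sigma_mz$ for $p>m$. By \eqref{E:run}, $z_p$ is fixed by $\sigma_m,\ldots,\sigma_{p-2}$. So every weak limit point of $(z_p)$ lies in $\CH_{m-1}$. As $P_{m-1}z_p=P_{m-1}z=0$, the sequence tends weakly to $0$. But $P_mz_p=P_m\sigma_mz$ for all $p$, hence $P_m\sigma_mz=0$. Also $\sigma_mz\in\CH_{m+1}$. For the second inclusion compose with the automorphism $\sigma_j\mapsto\sigma_j^{-1}$, which does not change the tower.
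\end{proof}

A cocycle is a map $b$ from a group into $\CH$ with $b(gh)=b(g)+gb(h)$. It defines the affine isometric action $x\mapsto gx+b(g)$. This action has a fixed point if and only if $b$ is a coboundary, that is, $b(g)=gu-u$ for some $u$.

\begin{lemma}\label{L:hardy}
Let $\BB_\infty$ act by affine isometries on a Hilbert space, and suppose that $\sum_jj\,\|\sigma_jx-x\|<\infty$. Then for each $m\ge0$ there is a $K_m$-fixed point at distance at most $\sum_{j>m}(j-m)\|\sigma_jx-x\|$ from $x$. In particular:
\begin{enumerate}
\item a vector $v$ with $\sum_jj\,\|\sigma_jv-v\|<\infty$ belongs to the tame part;
\item a cocycle $c$ with $\sum_jj\,\|c(\sigma_j)\|<\infty$ is a coboundary.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_N=\omega(m+1,m+1+N,N)x$. The letter $\sigma_j$ occurs at most $j-m$ times in this braid, so $\|x_N-x\|$ is bounded by the stated sum. For $m<i<m+N$, \eqref{E:block} gives $\|\sigma_ix_N-x_N\|=\|\sigma_{i+N+1}x-x\|$, which tends to $0$ as $N\to\infty$. So any weak limit point of $(x_N)$ is fixed by $K_m$. Let $m\to\infty$ for (1), and take $m=0$, $x=0$ for (2).
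\end{proof}

\section{Labeled Subspaces and a Lieberman Theorem}

Let $\CH$ be tame. We use the following results from \cite[Sections 4 and 6]{EGK26}. The partial shifts $\alpha_i=\lim_N\sigma_i\sigma_{i+1}\cdots\sigma_N$, $i\ge1$, exist as strong limits and are isometries. They satisfy $\alpha_i=\sigma_i\alpha_{i+1}$ and
\[
\alpha_j\alpha_i=\alpha_i\alpha_{j-1},\quad\sigma_j\alpha_i=\alpha_i\sigma_{j-1}\quad(j>i),\qquad
\sigma_j\alpha_i=\alpha_i\sigma_j\quad(j\le i-2).
\]
The space $\CH$ is the orthogonal sum of labeled subspaces $L_\chi$, indexed by the finite sets $\chi\subset\NN=\{1,2,\ldots\}$, and $\CH_m$ is the sum of those with $\chi\subset\{1,\ldots,m\}$. The isometry $\alpha_i$ maps $L_\chi$ onto $L_{\chi'}$, where $\chi'$ is obtained by adding $1$ to all elements $\ge i$ of $\chi$. In particular $\dim L_\chi$ depends only on the rank $|\chi|$. We say that $\CH$ has bounded rank if $L_\chi=0$ for large $|\chi|$.

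Let $E_i$ be the projection onto $\alpha_i\CH=\bigoplus_{\chi\not\ni i}L_\chi$. The relations above give
\begin{equation}\label{E:E}
\sigma_iE_{i+1}\sigma_i^{-1}=E_i,\qquad\sigma_jE_i=E_i\sigma_j\quad(j\ne i-1,i).
\end{equation}
For representations of $\Sym_\infty$ it follows at once that the group permutes the $L_\chi$. For braids this can fail, but only at the price of exponential growth.

\begin{lemma}\label{L:growth}
Suppose that $\sigma_i^2$ does not commute with $E_{i+1}$ for some $i$. Then $\CH$ does not have bounded rank, and there is $c>0$ with $\dim\CH_m\ge2^{cm}$ for all large $m$.
\end{lemma}

\begin{proof}
There are a sign, an index $m\ge i$ and a unit vector $w\in\CH_m$ with
\[
\delta:=\|(1-E_{i+1})\sigma_i^{\pm2}\alpha_{i+1}w\|>0 .
\]
Let $v=\alpha_{i+1}^nw$. It is fixed by $\sigma_j$ for $i<j<i+n$, since it lies in the range of $\alpha_j^2=\alpha_{j+1}\alpha_j$. The same $\sigma_j$ commute with
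\[
g=\sigma_i\cdots\sigma_{i+n-2}\,\sigma_{i+n-1}^2\,\sigma_{i+n-2}\cdots\sigma_i .
\]
So they fix the unit vector $u=g^{\pm1}v\in\CH_{m+n}$. By \eqref{E:E}, $\|(1-E_j)u\|$ is the same for all $j$ with $i<j\le i+n$. We show that it equals $\delta$.

For the sign $+$ take $j=i+n$. Then $E_j$ commutes with $\sigma_i,\ldots,\sigma_{i+n-2}$, and
\[
\sigma_{i+n-2}\cdots\sigma_iv=\alpha_i^{n-1}\alpha_{i+1}w,\qquad
(1-E_{i+n})\sigma_{i+n-1}^2\alpha_i^{n-1}=\alpha_i^{n-1}(1-E_{i+1})\sigma_i^2 .
\]
For the sign $-$ take $j=i+1$. We have $g^{-1}=(\sigma_i^{-1}g'\sigma_i)\sigma_i^{-2}$ with $g'\in K_i$, and the bracket commutes with $E_{i+1}$ by \eqref{E:E}. Moreover $v=\alpha_{i+2}^{n-1}\alpha_{i+1}w$, and $\alpha_{i+2}$ commutes with $\sigma_i$ and $E_{i+1}$. In both cases the value is $\delta$.

If $u_\chi$ is the component of $u$ in $L_\chi$, then
$\sum_\chi|\chi|\,\|u_\chi\|^2=\sum_j\|(1-E_j)u\|^2\ge\delta^2n$.
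Hence $L_\chi\ne0$ for some rank $k$ with $\delta^2n\le k\le m+n$. It follows that $\dim\CH_{2(m+n)}\ge\binom{2(m+n)}{k}\ge2^{\delta^2n}$, for every $n$.
\end{proof}

Let $\BB_{k,\infty}\subset\BB_\infty$ be the stabilizer of the set $\{1,\ldots,k\}$. For $k\ge1$ it is generated by $\sigma_k^2$ and the $\sigma_j$ with $j\ne k$, see \cite{Ma97}. Let $F\BB_k=\ZZ^k\rtimes\BB_k$ be the framed braid group, with $F\BB_0$ trivial. There is a surjection $\BB_{k,\infty}\to F\BB_k$ which deletes the other strands and records the total linking number of each of the first $k$ strands with them.

Its kernel is the normal closure of $K_k$. This is clear for $k\le1$. For $k\ge2$ put $t=\sigma_k^2$ and $a=\sigma_{k-1}$. In $\BB_\infty$ the element $t$ commutes with $ata$, and $ata^{-1}=\sigma_k^{-1}\sigma_{k-1}^2\sigma_k$ commutes with $\sigma_{k+1}t\sigma_{k+1}^{-1}=\sigma_k^{-1}\sigma_{k+1}^2\sigma_k$. Modulo $K_k$, therefore, $t$ commutes with $ata^{-1}$, and hence with $a^2$. It also commutes with $\sigma_1,\ldots,\sigma_{k-2}$, and so with the stabilizer of the last strand in $\BB_k$. Its conjugates under $\BB_k$ thus satisfy the relations of the standard generators of $\ZZ^k\subset F\BB_k$, which gives an inverse map.

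For a representation $\tau$ of $F\BB_k$, let $I_k(\tau)$ be the representation of $\BB_\infty$ induced from the pull-back of $\tau$ to $\BB_{k,\infty}$.

\begin{theorem}\label{T:lieberman}
Let $\CH$ be tame. Suppose that it has bounded rank, or that $\liminf_m\frac1m\log(1+\dim\CH_m)=0$. Then
\[
\CH\cong\bigoplus_{k\ge0}I_k(\tau_k)
\]
for representations $\tau_k$ of $F\BB_k$ which are unique up to equivalence. The irreducible tame representations of bounded rank are exactly the $I_k(\tau)$ with $\tau$ irreducible.
\end{theorem}

\begin{proof}
By Lemma \ref{L:growth} and \eqref{E:E}, conjugation by $\sigma_i$ interchanges $E_i$ and $E_{i+1}$ and fixes the other $E_j$. So $gL_\chi=L_{g(\chi)}$ for all $g$. Hence $\bigoplus_{|\chi|=k}L_\chi$ is induced from the representation of $\BB_{k,\infty}$ on $L_{\{1,\ldots,k\}}$. This space lies in $\CH_k$, so $K_k$ acts trivially and the representation factors through $F\BB_k$.

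Conversely, $I_k(\tau)$ is an orthogonal sum of copies of the space of $\tau$, indexed by the sets $\chi$ of size $k$. If $\chi\subset\{1,\ldots,m\}$, the corresponding copy is a translate of the first one by an element of $\BB_m$, so it is fixed by $K_m$. Thus $I_k(\tau)$ is tame. The range of $\alpha_i$ is the sum of the copies with $i\notin\chi$, so these copies are the labeled subspaces. Finally, an intertwiner between tame representations intertwines the $\alpha_i$ and $\alpha_i^*$, and so preserves labels. Intertwiners between two sums of the stated form therefore correspond bijectively to bounded families of intertwiners between their $\tau_k$.
\end{proof}

If all $\sigma_j^2$ act trivially, the hypothesis of Lemma \ref{L:growth} never holds and $\tau_k$ factors through $\Sym_k$. The proof then gives Lieberman's theorem. For $k=1$ we obtain the representations of Tong, Yang and Ma \cite{TYM96} with a parameter of modulus one. We do not classify tame representations of exponential growth. The next section shows that many of them are nevertheless rigid.

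\section{Non-splitting Representations and Cohomology}

From now on we regard Hilbert spaces as real, by taking the real part of the inner product.

\begin{definition}
Let $r\ge2$ and $\kappa\ge1$. A representation of $\BB_n$, $r\le n\le\infty$, is $(r,\kappa)$-non-splitting if for all vectors $v$
\begin{equation}\label{E:NS}
\|\sigma_1v-v\|^2\le\kappa\Big(\|\sigma_1^2v-v\|^2+\sum_{j=2}^{r-1}\|\sigma_jv-v\|^2\Big).
\end{equation}
\end{definition}

The elements on the right generate the stabilizer of the first strand in $\BB_r$ \cite{Ma97}. So the condition says that the representation cannot single out a strand. We borrow the name from a condition of similar purpose for Hurwitz spaces \cite{EVW16}. By conjugation, \eqref{E:NS} also holds for any $r-1$ consecutive generators. It passes to subrepresentations and ultraproducts.

\begin{lemma}\label{L:nonpure}
For every non-pure braid $\beta$ there are $r$ and $\kappa$ such that every representation of $\BB_n$, $n\ge r$, in which $\beta$ acts trivially is $(r,\kappa)$-non-splitting.
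\end{lemma}

\begin{proof}
Choose $r\ge5$ with $\beta\in\BB_r$. The normal closure of $\beta$ in $\BB_r$ maps onto a non-trivial normal subgroup of $\Sym_r$, which is transitive. So modulo this normal closure $\sigma_1$ equals a word in $\sigma_1^2,\sigma_2,\ldots,\sigma_{r-1}$ and their inverses. If this word has length at most $\ell$, with $\ell\ge1$, then $\kappa=\ell^2$ will do.
\end{proof}

For the rest of this section $\CH$ is a tame $(r,\kappa)$-non-splitting representation of $\BB_\infty$, and
\[
\theta=\Big(1-\frac1{2\kappa}\Big)^{1/2},\qquad M_j=\frac12(\sigma_j+\sigma_j^{-1}).
\]

\begin{lemma}\label{L:contract}
The operator $M_m$ maps $\CD_m$ into $\CD_{m+1}$ with norm at most $\theta$. For all $u\in\CH$ and $m\ge0$,
\[
\|u-P_mu\|^2\le(1-\theta)^{-2}\sum_{j>m}\|\sigma_ju-u\|^2 .
\]
\end{lemma}

\begin{proof}
Let $z\in\CD_m$. By Lemma \ref{L:toy}, $M_mz\in\CD_{m+1}$ and $\|\sigma_mz-z\|^2=2\|z\|^2$. As $z$ is fixed by $K_m$, \eqref{E:NS} gives $2\|z\|^2\le\kappa\|\sigma_mz-\sigma_m^{-1}z\|^2$. The parallelogram law now gives $\|M_mz\|\le\theta\|z\|$.

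Put $z_l=M_{m+l-1}\cdots M_mz$, with $z_0=z$. Then $\|z_l\|\le\theta^l\|z\|$ and
$\ip{u,z}=\sum_{l\ge0}\ip{(1-M_{m+l})u,z_l}$.
So the component of $u$ in $\CD_m$ has norm at most $\sum_l\theta^l\|\sigma_{m+l}u-u\|$. Now sum the squares and use Young's inequality for convolutions.
\end{proof}

For a cocycle $b$ we write
\[
y_j=-b(\sigma_j)-b(\sigma_j^{-1})=(\sigma_j^{-1}-1)b(\sigma_j).
\]

\begin{theorem}\label{T:tame}
Suppose that $\CH$ has no non-zero invariant vectors. Let $b$ be a cocycle with $\|b(\sigma_j)\|=O(\rho^j)$, where $\rho\ge1$ and $\theta\rho^5<1$. Then there are $\xi_m\in\CD_m$ with
\[
\|\xi_m\|\le\sum_{l\ge0}\theta^l\|y_{m+l}\|
\]
such that $w_m=\xi_1+\cdots+\xi_m$ satisfies $P_mb(g)=gw_m-w_m$ for all $g\in\BB_m$.
\end{theorem}

\begin{proof}
We first show that $b(K_m)\perp\CH_m$. Let $z\in\CD_m$. The map $g\mapsto\ip{b(g),z}$ is a homomorphism on $K_m$, so $\ip{b(\sigma_j),z}$ does not depend on $j>m$. If $g$ commutes with $\sigma_j$, then $(g-1)b(\sigma_j)=(\sigma_j-1)b(g)$ is orthogonal to $z$. Hence
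\[
\ip{b(\sigma_j),z}=\ip{b(\sigma_j),M_{j-2}\cdots M_mz}=O((\theta\rho)^j),
\]
and this number is zero. The assertion follows, since $\CH_m=\CD_1\oplus\cdots\oplus\CD_m$.

Let $\BB_\infty$ act linearly on $\tH=\CH\oplus\RR$ by
\[
g(z,t)=\big(gz,\;t+\ip{b(g^{-1}),z}\big).
\]
The norm of $g$ on $\tH$ is at most $1+\|b(g)\|$. By the first paragraph, $K_m$ acts trivially on $\tH_m=\CH_m\oplus\RR$. We have $M_j(z,t)=(M_jz,\,t-\frac12\ip{y_j,z})$. Define $\xi_m\in\CD_m$ by
\[
\ip{\xi_m,z}=\frac12\sum_{l\ge0}\ip{y_{m+l},M_{m+l-1}\cdots M_mz}\qquad(z\in\CD_m).
\]
The required bound follows from Lemma \ref{L:contract}. The same lemma shows that on $\tH_m$
\begin{equation}\label{E:near}
M_{m+N-1}\cdots M_m=Q_m+O((\theta\rho)^N),\qquad Q_m(z,t):=\big(P_{m-1}z,\;t-\ip{\xi_m,z}\big).
\end{equation}
Here and below the error terms are in operator norm, and the implied constants do not depend on $N$.

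Next we allow the strand to travel some distance before it starts to cross at random. For $m\le p\le m+N+1$ put
\[
R_N(m,p)=M_{p+N-1}\cdots M_p\,\sigma_{p-1}\cdots\sigma_m .
\]
Its norm on $\tH$ is $O(N\rho^{2N})$. Let $\omega=\omega(m,p,N)=d_0\cdots d_N$. As $d_1,\ldots,d_N\in K_m$, \eqref{E:block} shows that $R_N(m,p)$ agrees with $\omega M_{m+N-1}\cdots M_m$ on $\tH_m$. The braid $\omega$ has norm $O(N^2\rho^{2N})$. It lies in $K_{m-1}$, so it fixes the range $\tH_{m-1}$ of $Q_m$. Therefore
\begin{equation}\label{E:far}
R_N(m,p)=Q_m+O\big(N^2(\theta\rho^3)^N\big)\qquad\text{on }\tH_m .
\end{equation}

Now fix $j$ and let $p=j+N+1$. We claim the following identity in the group algebra:
\begin{equation}\label{E:diamond}
R_N(j,p)\,R_N(j+1,j+1)=R_N(j,j)\,R_N(j+1,p)\,\sigma_j .
\end{equation}
Indeed, \eqref{E:run} gives
\[
(\sigma_{j+N}\cdots\sigma_j)\,M_{j+N}\cdots M_{j+1}=M_{j+N-1}\cdots M_j\,(\sigma_{j+N}\cdots\sigma_j),
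\]
and $M_{j+N-1}\cdots M_j$ commutes with $M_{p+N-1}\cdots M_p$. Apply \eqref{E:diamond} to a vector in $\tH_{j+1}$ and use \eqref{E:far} twice on each side. The errors are $O(N^3(\theta\rho^5)^N)$, so in the limit
\[
Q_jQ_{j+1}=Q_jQ_{j+1}\sigma_j\qquad\text{on }\tH_{j+1}.
\]
By \eqref{E:near}, $\sigma_j$ commutes with $Q_i$ for $i\ge j+2$. Hence for $j<m$ the map
\[
Q_1Q_2\cdots Q_m:\;(z,t)\mapsto\big(0,\;t-\ip{w_m,z}\big)
\]
on $\tH_m$ is unchanged when we precompose it with $\sigma_j$. So for $g\in\BB_m$ and $z\in\CH_m$ we have $\ip{b(g^{-1}),z}=\ip{w_m,gz-z}$. This is the assertion for $g^{-1}$.
\end{proof}

\begin{example}
The permutation representation on $\ell^2(\NN)$ violates \eqref{E:NS} at $v=\delta_1$, and the theorem fails for it. The cocycle $b(\sigma_j)=\delta_j+\delta_{j+1}$ has $b(\sigma_1^2)\ne0$, although $\sigma_1^2$ acts trivially.
\end{example}

\section{From Finite Braid Groups to Tame Representations}

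Let $b$ be a cocycle of $\BB_n$. Indices run through $1,\ldots,n-1$, and terms with other indices are omitted. Put
\[
G_{ij}=\ip{y_i,y_j},\qquad q_j=\sum_{|i-j|\le1}\|(\sigma_i-1)b(\sigma_j)\|^2 .
\]
Then $\|y_j\|^2\le q_j\le12\|b(\sigma_j)\|^2$. Given positive weights $\mu_j$, put $s_i=\sum_j\mu_jG_{ij}$.

\begin{lemma}\label{L:gram}
For all real numbers $f_j$ the following hold:
\begin{align}
&0\le\|(\sigma_j-1)b(\sigma_i)\|^2=G_{ij}\le\sqrt{q_iq_j}\qquad\text{if }|i-j|\ge2,\label{E:pos}\\
&\|b(\sigma_j)-b(\sigma_{j+1})\|\le3\sqrt{q_j}+3\sqrt{q_{j+1}},\label{E:diff}\\
&\sum_{j:\,|j-i|\ge2}\mu_jG_{ij}\le s_i+\sum_{j=i\pm1}\mu_j\sqrt{q_iq_j},\label{E:local}\\
&\Big\|\sum_jf_j\mu_jy_j\Big\|^2\le\sum_jf_j^2\mu_js_j+\sum_j(f_j-f_{j+1})^2\mu_j\mu_{j+1}\sqrt{q_jq_{j+1}}.\label{E:cutoff}
\end{align}
\end{lemma}

\begin{proof}
For $|i-j|\ge2$ the generators commute. Hence $(\sigma_j-1)b(\sigma_i)=(\sigma_i-1)b(\sigma_j)$, and $G_{ij}$ is the inner product of these two equal vectors. This gives \eqref{E:pos}, and \eqref{E:local} follows from $G_{ii}\ge0$ and the Cauchy--Schwarz inequality. With $\sigma=\sigma_j$ and $\tau=\sigma_{j+1}$, the braid relation reads
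\[
b(\sigma)-b(\tau)=(\tau-1)b(\sigma)-(\sigma\tau-1)b(\sigma)+(\tau\sigma-1)b(\tau)-(\sigma-1)b(\tau),
\]
which gives \eqref{E:diff}. The left side of \eqref{E:cutoff} equals
\[
\sum_jf_j^2\mu_js_j-\frac12\sum_{i,j}(f_i-f_j)^2\mu_i\mu_jG_{ij},
\]
and by \eqref{E:pos} we may drop the terms with $|i-j|\ge2$.
\end{proof}

\begin{theorem}\label{T:key}
Given $r$ and $\kappa$, there are $n_0$ and $C_0$ with the following property. For each $n\ge n_0$ there are weights $1\le\mu_j\le C_0$ such that every cocycle of $\BB_n$ in every $(r,\kappa)$-non-splitting representation satisfies
\[
\sum_jq_j\le C_0\Big\|\sum_j\mu_jy_j\Big\|^2 .
\]
\end{theorem}

\begin{proof}
Let $L$ be a large integer, depending only on $\kappa$, to be fixed at the end. Put $\lambda=e^{2/L}$ and assume that $\theta\lambda^5<1$. The letter $C$ denotes constants which depend on $\kappa$ but not on $L$.

\smallskip\noindent\emph{Step 1: the weights.}
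For $T\ge\max(L,r)$ and $n\ge T+2$ choose a function
\[
h:\{1,\ldots,n-1\}\to\{0,\ldots,3T\}
\]
with increments $\pm1$, all of whose maximal monotone runs have at least $T$ steps. For example, alternate runs of length $T$ and lengthen the last one. Starting from any index, $h$ is monotone for at least $T/2$ steps in one of the two directions. Put $\mu_j=\lambda^{h(j)}$. We claim that for some $T$
\begin{equation}\label{E:claim}
\sum_jq_j\le T\lambda^{3T}\sum_j|s_j|
\end{equation}
holds for all $n\ge T+2$ and all cocycles under consideration.

This implies the theorem. Let $Y=\sum\mu_jy_j$ and $q=\sum q_j$. For suitable signs we have $\sum|s_j|=\ip{Y,\sum\pm y_j}$. By \eqref{E:pos},
\[
\Big\|\sum_j\pm y_j\Big\|^2\le\sum_{i,j}\mu_i\mu_j|G_{ij}|\le\|Y\|^2+4\lambda^{6T}q .
\]
So \eqref{E:claim} gives $q\le T\lambda^{3T}\|Y\|(\|Y\|+2\lambda^{3T}\sqrt q)$, and this bounds $q$ by a multiple of $\|Y\|^2$.

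\smallskip\noindent\emph{Step 2: choice of a centre.}
Suppose that for every $T$ there is a cocycle $b^T$, in a representation $\CH^T$, which violates \eqref{E:claim}. With $a_j=q_j/\mu_j$ we have $T\sum|s_j|<\sum a_j$. There is an index $j_0$ with
\[
\sum_je^{-|j-j_0|/L}\big(a_j+T|s_j|\big)\le6\sum_{|j-j_0|\le L}a_j .
\]
Indeed, summed over all $j_0$, the left side is at most $6L\sum a_j$ and the right side is at least $6L\sum a_j$. The left side is positive, hence so is the right side.

Renumber the generators so that $j_0=0$. Divide the weights by $\mu_0\ge1$, which preserves the inequality, and rescale $b^T$. We obtain $\lambda^{-|j|}\le\mu_j\le\lambda^{|j|}$ and
\begin{equation}\label{E:norm}
\sum_{|j|\le L}\frac{q_j}{\mu_j}=1,\qquad\sum_je^{-|j|/L}\frac{q_j}{\mu_j}\le6,\qquad|s_j|\le\frac{6e^{|j|/L}}{T}.
\end{equation}
In particular
\begin{equation}\label{E:size}
\sum_{|j|\le L}q_j\ge e^{-2},\qquad\sum_je^{-3|j|/L}q_j\le6 .
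\end{equation}

Reversing the order of the generators is an inner automorphism of $\BB_n$, so it preserves \eqref{E:NS}. We may therefore assume that $h$ is monotone on $[0,T/2]$. Pass to a subsequence along which the direction of monotonicity is constant, and along which the smallest existing index $p\ge-2L$ is constant. Fix a free ultrafilter. From now on $\mu_j$, $q_j$ and $G_{ij}$ denote the limits along it. The estimates \eqref{E:pos}, \eqref{E:local}, \eqref{E:norm} and \eqref{E:size} persist, now with $s_j=0$. There are two cases:
\begin{itemize}
\item[(U)] $\mu_j=\lambda^j$ for all $j\ge0$;
\item[(D)] $\mu_j=\lambda^{-j}$ for all $j\ge0$, and hence $\sum_{j\ge0}e^{j/L}q_j\le6$.
\end{itemize}
In both cases $G_{ij}$ decays exponentially as $j\to\infty$, for each fixed $i$. In case (U) this follows from \eqref{E:local}, and in case (D) from \eqref{E:pos}.

\smallskip\noindent\emph{Step 3: a tame limit.}
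The generators $\sigma_j$, $j\ge p$, define a non-splitting representation of a copy $B$ of $\BB_\infty$ on the ultraproduct of the spaces $\CH^T$. Let $v^T=b^T(\sigma_0)$. These vectors may be unbounded. However, \eqref{E:pos}, \eqref{E:diff} and \eqref{E:size} show that for each $g\in B$ and $i\ge p$ the sequences
\[
(g-1)b^T(\sigma_i)\qquad\text{and}\qquad b^T(g)-\deg(g)v^T
\]
are bounded in $T$. So $c(g)=((g-1)v^T)_T$ is a cocycle in the ultraproduct, with $\|c(\sigma_j)\|^2=G_{0j}$ for $j\ge2$. By Lemma \ref{L:hardy}(2) it is a coboundary. After changing $v^T$ by a bounded sequence we may thus assume that $(g-1)v^T\to0$ for all $g\in B$. Then
\[
b(g)=\big(b^T(g)-\deg(g)v^T\big)_T
\]
is a cocycle of $B$, and
\begin{equation}\label{E:same}
(g-1)b(\sigma_i)=\big((g-1)b^T(\sigma_i)\big)_T .
\end{equation}
By the decay of $G_{ij}$ and Lemma \ref{L:hardy}(1), $b$ takes values in the tame part. Let $\CH$ be the orthogonal complement of the invariant vectors in the tame part, and replace $b$ by its projection to $\CH$. This does not affect \eqref{E:same}.

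By \eqref{E:same}, the vectors $y_j$ of $b$ are represented by those of the $b^T$. Moreover \eqref{E:same} and \eqref{E:size} give
\begin{equation}\label{E:mass}
\sum_{|j|\le L}\|b(\sigma_j)\|^2\ge2\eta,\qquad\eta:=e^{-2}/24 .
\end{equation}
By \eqref{E:diff} and \eqref{E:size}, $\|b(\sigma_j)\|=O(\lambda^j)$. So Theorem \ref{T:tame} applies. We keep the present numbering: $P_m$ projects onto the vectors fixed by all $\sigma_j$ with $j>m$, and $w_m=\xi_p+\cdots+\xi_m$.

\smallskip\noindent\emph{Step 4: a bounded potential.}
There is $m\ge2L$ such that
\begin{equation}\label{E:pot}
\sum_{|i|\le L}\|(1-P_m)b(\sigma_i)\|^2\le\eta\qquad\text{and}\qquad\|w_m\|\le C .
\end{equation}
Indeed, Lemma \ref{L:contract} and Theorem \ref{T:tame} give
\[
\sum_{|i|\le L}\|(1-P_m)b(\sigma_i)\|^2\le C\sum_{|i|\le L}\sum_{j>m}G_{ij},\qquad
\|w_m\|^2\le C\sum_{j\ge p}\theta^{\max(j-m,0)}q_j .
\]
In case (D) the first bound tends to $0$ as $m\to\infty$, and the second is at most $C$ for all $m$. In case (U) the first bound is at most $Ce^{-2m/L}$, by \eqref{E:local} and \eqref{E:size}. The second is at most $Ce^{3m/L}$, by \eqref{E:size} and $\theta\le e^{-3/L}$. So we can take $m=AL$, with an integer $A\ge2$ depending only on $\kappa$.

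\smallskip\noindent\emph{Step 5: the contradiction.}
Let $f_j=\min\{1,\max\{0,2-|j|/L\}\}$ and $J=\sum_jf_j\mu_jy_j\in\CH$. Passing to the limit in \eqref{E:cutoff} and using \eqref{E:size}, we get $\|J\|\le C/L$. On the other hand, for $p\le j<m$,
\[
\ip{y_j,w_m}=\ip{b(\sigma_j),\sigma_jw_m-w_m}=\|P_mb(\sigma_j)\|^2 .
\]
Together with \eqref{E:mass} and \eqref{E:pot} this yields
\[
e^{-2}\eta\le\sum_jf_j\mu_j\|P_mb(\sigma_j)\|^2=\ip{J,w_m}\le\frac CL .
\]
Since $C$ does not depend on $L$, this is false for large $L$. We fix such an $L$, and \eqref{E:claim} is proved.
\end{proof}

\section{Kazhdan Quotients and Coxeter's Groups}

The reduced cohomology $\overline H^1$ is the space of cocycles modulo pointwise limits of coboundaries. We use three standard facts. A finitely generated group has (T) if $\overline H^1$ vanishes for all its unitary representations \cite[Theorem 6.1]{Sh00}. Every affine isometric action of a group with (T) on a Hilbert space has a fixed point. Property (T) passes to quotients, and a subgroup of finite index has it if and only if the whole group does. For the last two see \cite{BHV08}.

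\begin{theorem}\label{T:general}
Given $r$ and $\kappa$, let $n_0$ be as in Theorem \ref{T:key}. Let $\CH$ be an $(r,\kappa)$-non-splitting representation of $\BB_n$ with $n\ge n_0$.
\begin{itemize}
\item[(a)] Every class in $\overline H^1(\BB_n,\CH)$ is represented by a homomorphism $g\mapsto\deg(g)v$, where $v$ is an invariant vector.
\item[(b)] Suppose that a braid $\gamma\in\BB_d$ with $\deg\gamma\ne0$ and $d\le n$ acts trivially on $\CH$. Then $H^1(\BB_n/\ncl\gamma,\CH)=0$, and \eqref{E:gap} holds with a constant depending only on $r$, $\kappa$ and $\gamma$.
\end{itemize}
\end{theorem}

\begin{proof}
The cocycles form a Hilbert space with norm $\|b\|^2=\sum\mu_j\|b(\sigma_j)\|^2$. The coboundary map $\partial$, given by $(\partial v)(g)=gv-v$, has adjoint $\partial^*b=\sum\mu_jy_j$.

(a) Each reduced class contains a cocycle with $\partial^*b=0$. By Theorem \ref{T:key} all $q_j$ vanish. By \eqref{E:diff} the vectors $b(\sigma_j)$ are then all equal, and their common value is invariant.

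(b) Let $b$ be a cocycle of the quotient. For each $j$ choose a translate $\gamma'$ of $\gamma$ on $d$ consecutive strands which include $j$ and $j+1$. Since $\gamma'$ is conjugate to $\gamma$, we have $b(\gamma')=0$. Expanding by the cocycle identity, $b(\gamma')-\deg(\gamma)b(\sigma_j)$ is a sum of boundedly many terms
\[
\pm\big((g-1)b(\sigma_i)+b(\sigma_i)-b(\sigma_j)\big),
\]
where $\sigma_i$ and the word $g$ of bounded length involve only these strands. By \eqref{E:pos} and \eqref{E:diff},
\[
\|b(\sigma_j)\|^2\le C_\gamma\sum_{|i-j|\le d}q_i .
\]
Theorem \ref{T:key} now gives $\|\partial^*b\|\ge c\|b\|$ for all cocycles of the quotient, with $c>0$ depending only on $r,\kappa,\gamma$. Hence $\partial$ maps onto the space of these cocycles, and $\|\partial v\|\ge c\|v\|$ for $v\perp\ker\partial$. As $\mu_j\le C_0$, this is \eqref{E:gap}.
\end{proof}

\begin{theorem}\label{T:main}
Let $\beta$ be a non-pure braid and $\Gamma_n=\BB_n/\ncl\beta$. There is $n_0$ such that the following hold for all $n\ge n_0$.
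\begin{itemize}
\item[(a)] The commutator subgroup of $\Gamma_n$ has property (T).
\item[(b)] If $\deg\beta\ne0$, then $\Gamma_n$ has property (T). Moreover \eqref{E:gap} holds in all unitary representations of $\Gamma_n$, with a constant depending only on $\beta$.
\item[(c)] Every subgroup of finite index in $\BB_n$ which contains $\ncl\beta$ has first Betti number $1$.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma \ref{L:nonpure} all representations of $\Gamma_n$ are non-splitting, with $r$ and $\kappa$ depending only on $\beta$. So (b) follows from Theorem \ref{T:general}(b) with $\gamma=\beta$. If $\deg\beta\ne0$, the commutator subgroup has finite index, and (a) follows too.

Suppose that $\deg\beta=0$. Let $Z\subset\Gamma_n$ be generated by the full twist, which is central and has degree $n(n-1)$. The group $\Gamma_n/Z$ has finite abelianization. The proof of Theorem \ref{T:general}(a) shows that any of its cocycles with $\partial^*b=0$ is a homomorphism, and hence zero. So its reduced cohomology vanishes in all unitary representations, and it has (T). The commutator subgroup of $\Gamma_n$ is the kernel of $\deg$. It meets $Z$ trivially and maps onto a subgroup of finite index in $\Gamma_n/Z$. This proves (a).

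For a subgroup $\Lambda$ as in (c), Shapiro's lemma gives $H^1(\Lambda,\CC)=H^1(\BB_n,\CC[\BB_n/\Lambda])$. In finite dimensions cohomology and reduced cohomology agree. By Theorem \ref{T:general}(a) this space is one-dimensional.
\end{proof}

The hypotheses in (b) cannot be weakened. If $\deg\beta=0$, then $\Gamma_n$ maps onto $\ZZ$. If $\beta$ is pure, then $\Gamma_n$ acts on $\CC^n$ by permutations, and the vector with coordinates $j-\frac{n+1}2$ shows that the constant in \eqref{E:gap} grows at least like $n^2$. Property (T) itself can also fail for pure $\beta$. To see this we use the classical degenerate case of the Burau representation, compare \cite{DM86}.

\begin{example}\label{X:burau}
Let $n\ge4$ and $\zeta=-e^{2\pi i/n}$, so that $|\zeta-1|=2\cos(\pi/n)$. This number is the largest eigenvalue of the adjacency matrix of a path with $n-1$ vertices. Hence there are unit vectors $u_1,\ldots,u_{n-1}$ in a complex Hilbert space with
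\[
\ip{u_j,u_{j+1}}=-|\zeta-1|^{-1},\qquad\ip{u_i,u_j}=0\quad(|i-j|\ge2),
\]
and they satisfy a linear relation with positive coefficients. Using the complex inner product, define affine reflections
\[
\sigma_jx=x+(\zeta-1)\big(\ip{x,u_j}-1\big)u_j .
\]
Any two of their mirrors meet, so the braid relations can be checked on linear parts. For projections $P,P'$ of rank one, the operators $1+(\zeta-1)P$ and $1+(\zeta-1)P'$ braid if $\operatorname{tr}(PP')=-\zeta(\zeta-1)^{-2}=|\zeta-1|^{-2}$. So we obtain an affine isometric action of $\BB_n$. It has no fixed point, because the equations $\ip{x,u_j}=1$ contradict the linear relation. Finally, $\sigma_1^k$ acts trivially if $k$ is even and $n=k$, or if $k$ is odd and $n=2k$.
\end{example}

\begin{corollary}\label{C:coxeter}
Let $k\ge3$ and $\Gamma_n(k)=\BB_n/\ncl{\sigma_1^k}$.
\begin{itemize}
\item[(a)] If $k$ is odd, then for all large $n$ the group $\Gamma_n(k)$ is infinite and has property (T). Its Kazhdan constant for the Artin generators lies between two positive multiples of $n^{-1/2}$.
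\item[(b)] If $k$ is even, then $\Gamma_n(k)$ does not have property (T) for any $n\ge k$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) The group is infinite for $n\ge6$ by \cite{Co59}. Property (T) and the lower bound follow from Theorem \ref{T:main}(b). A group generated by a finite conjugacy class of torsion elements is finite (Dietzmann's lemma), so the class $X$ of $\sigma_1$ is infinite. The conjugation representation on $\ell^2(X)$ therefore has no non-zero invariant vectors. The vector $v=\sum_j\delta_{\sigma_j}$ has $\|v\|^2\ge n-1$, and $\|\sigma_iv-v\|\le4$ for all $i$. This gives the upper bound.

(b) By Example \ref{X:burau}, $\Gamma_k(k)$ does not have (T). The image of the pure braid group has finite index in $\Gamma_n(k)$. Deleting strands sends each conjugate of $\sigma_1^k$ to another such conjugate or to the identity. So this image maps onto the corresponding subgroup of finite index in $\Gamma_k(k)$, and $\Gamma_n(k)$ cannot have (T).
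\end{proof}

\begin{remarks}
(1) Let $k$ be odd, and let $\BB_n$ map densely into a compact group $U$ in such a way that $\sigma_1^k$ maps to the identity. For $n\ge n_0(k)$, Theorem \ref{T:main}(b) gives the random walk on $U$ driven by the Artin generators a spectral gap of at least $c(k)/n$ in $L^2(U)$, whatever $U$ is. This covers all finite quotients of $\Gamma_n(k)$. It also covers the closures of the projective images of the unitary Jones representations \cite{Jo87} at $q=e^{2\pi i/(2k)}$, where the ratio $-q$ of the eigenvalues of $\sigma_1$ has order $k$.

(2) The threshold $n_0$ must depend on $\beta$, since Example \ref{X:burau} shows that $\Gamma_{2k}(k)$ does not have (T) for odd $k\ge3$.
\end{remarks}

Our proof uses an ultraproduct and gives no value for $n_0$. It would be interesting to know the smallest $n$ for which $\Gamma_n(3)$ is an infinite Kazhdan group, and whether the threshold grows linearly in $k$. We have also treated only the first cohomology. Does Theorem \ref{T:general}(a) extend to all degrees up to a constant multiple of $n$?

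\begin{thebibliography}{EGK26}

\bibitem[BHV08]{BHV08} B.~Bekka, P.~de la Harpe, A.~Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem[BJS88]{BJS88} M.~Bo\.zejko, T.~Januszkiewicz, R.~Spatzier, Infinite Coxeter groups do not have Kazhdan's property, \emph{J. Operator Theory} 19 (1988), 63--67.

\bibitem[Co59]{Co59} H.~S.~M.~Coxeter, Factor groups of the braid group, \emph{Proc. Fourth Canadian Math. Congress (Banff, 1957)}, University of Toronto Press, 1959, 95--122.

\bibitem[DM86]{DM86} P.~Deligne, G.~D.~Mostow, Monodromy of hypergeometric functions and non-lattice integral monodromy, \emph{Publ. Math. IH\'ES} 63 (1986), 5--89.

\bibitem[EVW16]{EVW16} J.~Ellenberg, A.~Venkatesh, C.~Westerland, Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields, \emph{Ann. of Math.} 183 (2016), 729--786.

\bibitem[EGK26]{EGK26} D.~G.~Evans, R.~Gohm, C.~K\"ostler, Semi-cosimplicial Hilbert spaces with isometric coface operators, arXiv:2603.27373.

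\bibitem[FSS26]{FSS26} F.~Fournier-Facio, R.~Sauer, E.~Schesler, Higher Brin--Thompson groups are Kazhdan, arXiv:2610.09524.

\bibitem[GK09]{GK09} R.~Gohm, C.~K\"ostler, Noncommutative independence from the braid group $\BB_\infty$, \emph{Comm. Math. Phys.} 289 (2009), 435--482.

\bibitem[Jo87]{Jo87} V.~F.~R.~Jones, Hecke algebra representations of braid groups and link polynomials, \emph{Ann. of Math.} 126 (1987), 335--388.

\bibitem[KKN21]{KKN21} M.~Kaluba, D.~Kielak, P.~W.~Nowak, On property (T) for $\mathrm{Aut}(F_n)$ and $\mathrm{SL}_n(\ZZ)$, \emph{Ann. of Math.} 193 (2021), 539--562.

\bibitem[Kn88]{Kn88} S.~Knabe, Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets, \emph{J. Stat. Phys.} 52 (1988), 627--638.

\bibitem[Li72]{Li72} A.~Lieberman, The structure of certain unitary representations of infinite symmetric groups, \emph{Trans. Amer. Math. Soc.} 164 (1972), 189--198.

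\bibitem[Ma97]{Ma97} S.~Manfredini, Some subgroups of Artin's braid group, \emph{Topology Appl.} 78 (1997), 123--142.

\bibitem[Ni26]{Ni26} M.~Nitsche, computer-free proof of property (T) for $\mathrm{Aut}(F_n)$ for large $n$, 2026, as described in the introduction of \cite{FSS26}.

\bibitem[Ol85]{Ol85} G.~I.~Olshanski, Unitary representations of the infinite symmetric group: a semigroup approach, in \emph{Representations of Lie Groups and Lie Algebras}, Akad\'emiai Kiad\'o, 1985, 181--197.

\bibitem[Sh00]{Sh00} Y.~Shalom, Rigidity of commensurators and irreducible lattices, \emph{Invent. Math.} 141 (2000), 1--54.

\bibitem[TYM96]{TYM96} D.-M.~Tong, S.-D.~Yang, Z.-Q.~Ma, A new class of representations of braid groups, \emph{Commun. Theor. Phys.} 26 (1996), 483--486.

\end{thebibliography}

\end{document}
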